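# Strange duality for orthogonal and spin bundles on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oxbury constructed maps between level 2 theta functions for Spin$_m$ and Prym theta functions, and Pauly and Ramanan proved that they are isomorphisms. We extend this duality to every higher level, on every curve. More generally, we prove strange duality between orthogonal bundles of any ranks $m,l\ge3$ and any determinants. This realizes the "spin reciprocity" of Oxbury and Wilson as a perfect pairing.

## 1. Introduction

### Notation

Let $C$ be a smooth connected projective complex curve of genus $g\ge1$, with canonical bundle $\omega$. Fix $p\in C$ and a theta characteristic $\kappa$. Let $J_2$ be the group of 2-torsion line bundles, regarded as orthogonal line bundles.

For $\alpha\in J_2$, let $\mathcal M(m,\alpha)$ be the stack of rank $m$ orthogonal bundles $E$ with an *orientation*, that is, an isometry $\det E\cong\alpha$. Thus $\mathcal M(m,0)$ is the stack of $SO_m$-bundles. For $m\ge3$ there are two components $\mathcal M^\epsilon(m,\alpha)$, $\epsilon=0,1$. They contain the bundles
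$$N\oplus N^{-1}\oplus\mathcal O^{m-3}\oplus\alpha,\qquad \deg N=\epsilon. \tag{1}$$

An *$\omega$-orthogonal bundle* is a bundle $\mathcal F=F\otimes\kappa$ with $F$ orthogonal. A family of such bundles has a Pfaffian line bundle with a canonical section, which vanishes exactly where $H^0\neq0$ [LS, §7]. The family $E\otimes\mathcal F$ thus defines a line bundle $\mathcal P_{\mathcal F}$ on $\mathcal M(m,\alpha)$ with a section $\theta_{\mathcal F}$. Put
$$\mathcal P_{l,\beta}=\mathcal P_\kappa^{\,l-1}\otimes\mathcal P_{\kappa\beta}\qquad(\beta\in J_2).$$

Let $\mathcal N^\epsilon(m)$ be the stack of special Clifford bundles with spinor norm $\mathcal O(\epsilon p)$. These are the stack versions of Oxbury's spaces $\mathcal M^\pm(\mathrm{Spin}_m)$. Let $\mathcal N(m)$ be their union and $\mathcal P$ the pull-back of $\mathcal P_\kappa$ to it. Oxbury's line bundle $\Theta(\mathbb C^m)$ is $\mathcal P^2$.

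### Previous results

* At level 1, the nonzero sections $\theta_\kappa$ form a basis of $H^0(\mathcal N^\epsilon(m),\mathcal P)$; see [PR], [Bel3], [MW].
* At level 2, Oxbury [O1, O2] constructed maps from $H^0(\mathcal N^\epsilon(m),\mathcal P^2)^*$ to sums of spaces of Prym theta functions. Pauly and Ramanan [PR] proved that they are isomorphisms for all curves, and asked for a more general duality.
* For odd $m,l$, the spaces $H^0(\mathcal N(m),\mathcal P^l)$ and $H^0(\mathcal N(l),\mathcal P^m)$ have equal dimension, by Oxbury–Wilson [OW] and Mukhopadhyay–Wentworth [MW]. Oxbury asked whether they are naturally dual [O1, §6].
* In genus 0, Mukhopadhyay [Mu] proved rank-level duality for odd orthogonal Lie algebras with non-spin weights.

Dualities of the shape proved below are predicted in Chern–Simons theory [ABHS, CHS]. To my knowledge, no general duality at level $l\ge3$ had been proved in positive genus.

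### New results

**Theorem A.** *Let $m,l\ge3$, and let $C$, $\kappa$ and $\alpha,\beta\in J_2$ be arbitrary. The Pfaffian bundle of $E\otimes F\otimes\kappa$ on $\mathcal M(m,\alpha)\times\mathcal M(l,\beta)$ is isomorphic to $\mathcal P_{l,\beta}\boxtimes\mathcal P_{m,\alpha}$. Its canonical section induces an isomorphism*
$$H^0(\mathcal M(m,\alpha),\mathcal P_{l,\beta})^*\ \xrightarrow{\ \sim\ }\ H^0(\mathcal M(l,\beta),\mathcal P_{m,\alpha}).$$

**Theorem B.** *Let $m,l\ge3$ and let $C$ be arbitrary.*

1. *The sections $\theta_{\mathcal F}$, with $\mathcal F$ $\omega$-orthogonal of rank $l$, span $H^0(\mathcal N^\epsilon(m),\mathcal P^l)$.*
2. *The Pfaffian sections induce an isomorphism*
$$H^0(\mathcal N^\epsilon(m),\mathcal P^l)^*\ \cong\ \bigoplus_{\beta\in J_2}H^0_{(-1)^\epsilon}(\mathcal M(l,\beta),\mathcal P_\kappa^m),$$
*where the subscript denotes an eigenspace for reversal of orientation.*
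3. *If $m,l$ are odd, they induce an isomorphism $H^0(\mathcal N(m),\mathcal P^l)^*\cong H^0(\mathcal N(l),\mathcal P^m)$.*

For $l=2$, the components of $\mathcal M(2,\beta)$ have Jacobians or Pryms as coarse spaces. The statement in B(2) then becomes the Oxbury–Pauly–Ramanan duality.

**A conflict with the literature.** It is asserted in [MW, §1.6] that, for odd $m,l\ge5$ and $\alpha=\beta=0$, the map of Theorem A fails to be an isomorphism for some $\kappa$. Theorem A contradicts that assertion. I have not traced the discrepancy to a particular step of [MW]. The failures of genus 0 duality found there do not affect our proof, which uses only a spanning statement in genus 0. Section 7 gives an independent check in genus 1.

### Method

We degenerate to a rational nodal curve and return to all smooth curves using the WZW connection. This strategy is due to Belkale [Bel1, Bel2] and Abe [Abe] for other groups. There are two new ingredients.

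The first (§3) is a spanning theorem in genus 0, proved by resolving a symmetric degeneracy locus in a spinor variety. The description of bundles by a pencil of quadrics is in the spirit of Ramanan [R]. The second (§4) is that a sheaf which is not locally free at a node has two smoothings there, with different determinants. These supply exactly the conformal blocks that are missed on the nodal curve.

## 2. Pfaffians as conformal blocks

From now on $m,l\ge3$.

### 2.1. The Fock space

Let $V=\mathbb C^m$ and $\mathfrak g=\mathfrak{so}(V)$, with the usual isotropic weight vectors $e_1,\dots,e_{\lfloor m/2\rfloor}$. Write dominant weights as $\lambda=(\lambda^1,\lambda^2,\dots)$ and put $\psi=(l,0,\dots,0)$. "Level $l$" means level $2l$ of $\mathfrak{sl}_2$ if $m=3$, and level $(l,l)$ of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ if $m=4$. Fix a reflection $\rho\in O(V)$ that fixes $e_1$ and normalizes the Cartan and Borel subalgebras.

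Put $K=\mathbb C((s))$. Give $\mathbb H=V\otimes\mathbb C^l\otimes K$ the form $\operatorname{Res}(f,f')\,ds$, and let $\mathbb H_+=V\otimes\mathbb C^l[[s]]$. Let
$$W=Cl(\mathbb H)/Cl(\mathbb H)\mathbb H_+,\qquad v_0=1,\qquad v_1=\prod_{a=1}^l(e_1\otimes f_a\,s^{-1})\,v_0,$$
where $(f_a)$ is the standard basis of $\mathbb C^l$. We use the following facts [GNO, Ha].

* The group $O_m(K)\times O_l(K)$ acts projectively on $W$.
* The affine algebras $\hat{\mathfrak g}$ and $\widehat{\mathfrak{so}}_l$ act integrably, at levels $l$ and $m$. Each commutes with the other and with the other's loop group.
* The vector $v_\epsilon$ generates the irreducible $\hat{\mathfrak g}$-module $H_\epsilon$ of highest weight $\epsilon\psi$.
* For $D\in K$, the Virasoro operator implementing $D\partial_s+\frac12D'$ on $W$ is the sum of the Sugawara operators of $\hat{\mathfrak g}$ and $\widehat{\mathfrak{so}}_l$:
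$$\mathrm{Vir}(D)=\mathrm{Vir}'(D)+\mathrm{Vir}''(D).\tag{2}$$

For the moment allow $C$ to be integral and nodal, with $s$ a coordinate at the smooth point $p$. Let $E_\alpha=\mathcal O^{m-1}\oplus\alpha$ be obtained from $V\otimes\mathcal O$ by twisting the $(-1)$-eigenline of $\rho$ by $\alpha$. Trivialize $\alpha$ isometrically near $p$.

Let $\mathcal F$ be a torsion-free sheaf of rank $l$ with a symmetric $\omega$-valued form and $\chi(\mathcal F)=0$. Suppose it has a formal trivialization at $p$ in which the form is $\sum x_a^2\,ds$. By the residue theorem,
$$L_{\mathcal F}=H^0(C-p,E_\alpha\otimes\mathcal F)\subset\mathbb H$$
is isotropic.

**Lemma 1.** *The space $W/L_{\mathcal F}W$ is a line. In a flat family these lines form a line bundle.*

*Proof.* Write $L=L_{\mathcal F}$. For $n\gg0$, Riemann–Roch shows that $L_n=H^0(E_\alpha\otimes\mathcal F(np))$ is a Lagrangian in $s^{-n}\mathbb H_+/s^n\mathbb H_+$, and that $L/L_n\cong\mathbb H/s^{-n}\mathbb H_+$. The spin module of this finite-dimensional quadratic space is $W_n=Cl(s^{-n}\mathbb H_+)v_0$. We have $W=\bigwedge L\otimes_{\bigwedge L_n}W_n$, so $W/LW=W_n/L_nW_n$, which is a line. In a family, the $L_n$ form vector bundles. ∎

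Let $\phi_{\mathcal F}:W\to\mathbb C$ be the resulting nonzero functional, defined up to a scalar.

### 2.2. Standard facts

Put $\mathfrak g_{\rm out}=H^0(C-p,\mathfrak{so}(E_\alpha))\subset\hat{\mathfrak g}$. The space of conformal blocks is
$$B_\epsilon(C,\alpha)=(H_\epsilon/\mathfrak g_{\rm out}H_\epsilon)^*.$$

**(F1) Local freeness.** These spaces form a vector bundle of finite rank in any family of stable pointed curves with an orthogonal line bundle $\alpha$. See [TUY] for $\alpha=0$ and [HK, Theorems C, D] in general. For $m=4$ they are $\mathfrak{sl}_2$-blocks on the double cover defined by $\alpha$, so [TUY] applies.

**(F2) Genus zero.** Put $t=1/s$, and let $I\subset\mathbb C[t]$ be the ideal of $n$ distinct points. Then $\bar H=H_\epsilon/(\mathfrak g\otimes I)H_\epsilon$ is a finite-dimensional $\mathfrak g^{\oplus n}$-module involving only weights of level at most $l$. The multiplicity of $V_{\mu_1}\boxtimes\dots\boxtimes V_{\mu_n}$ in $\bar H$ is the coefficient of $[\epsilon\psi]$ in the fusion product $[\mu_1]\cdots[\mu_n]$ [TUY, Bea]. Fusion with $[\psi]$ is an involution of the set of level $l$ weights, and it replaces $\lambda^1$ by $l-\lambda^1$ [FS].

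**(F3) Uniformization.** Let $C$ be smooth, let $\Gamma=SO(E_\alpha)(C-p)$, and let $Gr^\epsilon$ be the components of the affine Grassmannian of $SO_m$. Then $\mathcal M^\epsilon(m,\alpha)=\Gamma\backslash Gr^\epsilon$ [BLS, He]. Sending $\gamma$ to the line in $W$ killed by $\gamma\mathbb H_+$ gives the standard embedding $Gr^\epsilon\to\mathbb P(H_\epsilon)$, and $H^0(Gr^\epsilon,\mathcal O(1))=H_\epsilon^*$ [Ku].

If $E$ corresponds to $\gamma$, the complex $L_{\mathcal F}\oplus\gamma\mathbb H_+\to\mathbb H$ computes the cohomology of $E\otimes\mathcal F$. By the construction of the Pfaffian from two Lagrangians [BD, §4], $\mathcal P_{\mathcal F}$ pulls back to $\mathcal O(1)\otimes W/L_{\mathcal F}W$, and $\theta_{\mathcal F}$ pulls back to $\phi_{\mathcal F}|_{H_\epsilon}$.

The central extension of $\Gamma$ acts on $\phi_{\mathcal F}$ by a character $\chi_{\mathcal F}$. By (F3), $H^0(\mathcal M^\epsilon(m,\alpha),\mathcal P_{\mathcal F})$ is the $\chi_{\mathcal F}$-eigenspace in $H_\epsilon^*$. Since $\mathfrak g_{\rm out}$ is perfect, this eigenspace lies in $B_\epsilon(C,\alpha)$.

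**Lemma 2.** *Let $C$ be smooth.*

*(a) The Pfaffian bundle on $\mathcal M(m,\alpha)\times\mathcal M(l,\beta)$ is $\mathcal P_{l,\beta}\boxtimes\mathcal P_{m,\alpha}$.*

*(b) The subspaces $H^0(\mathcal M^\epsilon(m,\alpha),\mathcal P_{l,\beta})$ of $B_\epsilon(C,\alpha)$, for $\beta\in J_2$, are linearly independent.*

*Proof.* (a) The square of the Pfaffian bundle is the determinant bundle of $E\otimes F\otimes\kappa$. Since $\det E$ and $\det F$ are fixed, the usual see-saw formula identifies it with $\mathcal P_\kappa^{2l}\boxtimes\mathcal P_\kappa^{2m}$. So the Pfaffian bundle differs from $\mathcal P_\kappa^l\boxtimes\mathcal P_\kappa^m$ by the line bundle of a $\mu_2$-torsor. By the Künneth formula it is an external product on each connected component.

To identify the first factor, take $F$ of the form (1). The summand $N\oplus N^{-1}$ contributes the determinant bundle of $E\otimes N\otimes\kappa$. This is $\mathcal P_\kappa^2$, again because $\det E$ is fixed. So the first factor is $\mathcal P_{l,\beta}$. The second is found symmetrically.

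(b) The bundles $\mathcal P_{l,\beta}$ have isomorphic squares, so the ratios of their characters take values $\pm1$. It suffices to show that the characters are distinct, that is, that the $\mathcal P_{\kappa\beta}$ are pairwise non-isomorphic on $\mathcal M^\epsilon(m,\alpha)$.

Pull back to $\mathrm{Pic}^\epsilon(C)$ using (1) and a Poincaré bundle. Then $\mathcal P_{\kappa\beta}$ becomes the determinant bundle of $N\otimes\kappa\beta$. Its ratio with the bundle for $\beta=0$ is the class corresponding to $\beta$ under the principal polarization. ∎

The main step is the following.

**Theorem C.** *For every smooth $C$, every $\alpha$ and every $\epsilon$, the functionals $\phi_{\mathcal F}|_{H_\epsilon}$, with $\mathcal F$ $\omega$-orthogonal of rank $l$, span $B_\epsilon(C,\alpha)$.*

## 3. A spanning theorem in genus zero

Let $T=\bigoplus_jT_j$ be an orthogonal sum of nondegenerate quadratic spaces, with
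$$\dim T=2d>0,\qquad l_j:=\dim T_j\le\min(l,d).$$
Let $Z$ act on the $T_j$ by distinct scalars $z_j$. Let $M$ be the irreducible $Cl(V\otimes T)$-module. It is a $\mathfrak g[t]$-module through $\xi t^n\mapsto\xi\otimes Z^n\in\mathfrak{so}(V\otimes T)$.

Let $OG$ be the variety of Lagrangians $\Lambda\subset T$, with both components. Let $u_\Lambda\in M$ span the line killed by $V\otimes\Lambda$. These lines form the bundle $\mathcal O(-m)$, where $\mathcal O(2)=\det\Lambda^*$.

The form $q_\Lambda(x,y)=(Zx,y)$ on $\Lambda$ has radical $\Lambda_0=\{x\in\Lambda:Zx\in\Lambda\}$. Put
$$X=\{\Lambda:\operatorname{rk}q_\Lambda\le l\},\qquad X^\circ=\{\Lambda:\operatorname{rk}q_\Lambda=\min(d,l),\ \Lambda\cap T_j=0\text{ for all }j\}.$$
For $\Lambda\in X^\circ$ put
$$u^0_\Lambda=u_\Lambda,\qquad u^1_\Lambda=\prod_{a=1}^l(e_1\otimes y_a)\,u_\Lambda,$$
where $(y_a)$ is a basis of $(\Lambda/\Lambda_0)^*\subset\Lambda^*=T/\Lambda$. If $d<l$, put $u^1_\Lambda=0$.

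Since $v_\epsilon$ generates $H_\epsilon$ over $\mathfrak g[t]$, evaluation at $v_\epsilon$ identifies $\operatorname{Hom}_{\mathfrak g[t]}(H_\epsilon,M)$ with a subspace $Y_\epsilon\subset M$.

**Proposition 3.** *The vectors $u^\epsilon_\Lambda$, for $\Lambda\in X^\circ$, lie in $Y_\epsilon$ and span it.*

### 3.1. From Lagrangians to blocks

Let $\Lambda\in X^\circ$. On $\mathbb P^1$, with $p=\infty$, consider
$$t-Z:\Lambda_0\otimes\mathcal O(-\infty)\to\Lambda\otimes\mathcal O.$$
This map is injective on fibres, because $\Lambda$ contains no eigenvector of $Z$. Its cokernel carries the meromorphic form
$$b(x,y)=((t-Z)^{-1}x,y)\,dt.$$
At $\infty$ this form is regular, with value $-q_\Lambda\,ds$ on the fibre $\Lambda/\Lambda_0$, so it is nondegenerate there. If $d<l$, add $l-d$ orthogonal copies of the theta characteristic $\mathcal O(-1)$. We obtain a bundle $\mathcal G$ of rank $l$ and degree $d-l$, with $H^0(\mathcal G)=\Lambda$ and $H^1(\mathcal G)=0$.

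The projections $\Lambda\to T_j$ are onto, because $\Lambda\cap T_j=0$. They induce surjections $\mathrm{ev}_j:\mathcal G_{z_j}\to T_j$, which we take to be zero on the added summands. The residue of $b$ at $z_j$ is the pull-back of the form of $T_j$.

Hence $\det b$ has a pole of order at most $l_j$ at $z_j$, and no other poles. It is a section of a line bundle of degree $-2d$. So the pole orders are exactly $l_j$, and there are no zeros. Splitting off the nondegenerate part of the residue gives a local frame near $z_j$ in which, with $x=t-z_j$,
$$b=(\text{form of }T_j)\,\frac{dx}{x}\ \oplus\ (\text{standard form of rank }l-l_j)\,dx.\tag{3}$$

Trivialize $\mathcal G$ at $\infty$ as in §2.1, and let $\tilde L=V\otimes H^0(\mathbb A^1,\mathcal G)\subset\mathbb H$. The map $\mathrm{ev}:\tilde L\to V\otimes T$ is surjective and $\mathfrak g[t]$-linear. By the residue theorem, $\sqrt{-1}\,\mathrm{ev}$ preserves the forms, so it makes $M$ a $Cl(\tilde L)$-module.

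Since $\tilde L/(V\otimes\Lambda)\cong\mathbb H/\mathbb H_+$, we have $W=Cl(\tilde L)/Cl(\tilde L)(V\otimes\Lambda)$. Therefore $\operatorname{Hom}_{Cl(\tilde L)}(W,M)$ is a line, spanned by a surjection
$$\Phi_\Lambda:W\to M,\qquad\Phi_\Lambda(v_0)=u_\Lambda.$$
The perfect Lie algebra $\mathfrak g[t]$ acts on this line, necessarily trivially. So $\Phi_\Lambda$ is $\mathfrak g[t]$-linear.

Choose $\tilde f_a\in H^0(\mathbb A^1,\mathcal G)$ with polar part $f_as^{-1}$ at $\infty$. Since $e_1$ is isotropic, $v_1=\prod_a(e_1\otimes\tilde f_a)v_0$. For $x\in\Lambda$, the residue theorem shows that $(\mathrm{ev}\tilde f_a,x)$ is minus the $a$-th coordinate of $x(\infty)$. Hence $\Phi_\Lambda(v_1)=u^1_\Lambda$ up to a nonzero scalar. This proves that $u^\epsilon_\Lambda\in Y_\epsilon$.

### 3.2. The degeneracy locus

**Lemma 4.** *The set $X^\circ$ is dense in $X$. If $d>l$, the determinantal scheme $X$ has pure codimension $\binom{d-l+1}2$ and is smooth along $X^\circ$.*

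*Proof.* First we show that $q$ is transverse to the rank strata wherever all $\Lambda\cap T_j$ vanish. This step uses no bound on the $l_j$.

A tangent vector to $OG$ is a skew map $\varphi:\Lambda\to\Lambda^*$. It changes $q|_{\Lambda_0}$ by $(Zx,\varphi y)+(Zy,\varphi x)$. Suppose $\sigma\in\mathrm{Sym}^2\Lambda_0$ annihilates all these variations. Then $(Z\otimes1)\sigma$ is symmetric, so it equals $(1\otimes Z)\sigma$. The image of $\sigma:\Lambda_0^*\to\Lambda_0$ is therefore $Z$-stable. It contains no eigenvector, so $\sigma=0$. This proves transversality.

Suppose $d\le l$. Extend $T_j$ to a nondegenerate subspace of dimension $d$. Graphs of anti-isometries from this subspace to its orthogonal complement occur in both components of $OG$, and they meet $T_j$ trivially. Together with transversality, this shows that $X^\circ$ is dense in $X=OG$.

Now suppose $d>l$. Every component of $X$ has dimension at least
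$$e(d)=\binom d2-\binom{d-l+1}2=(l-1)(d-l/2).$$
It suffices to show that each stratum of $X$ on which $I_j=\Lambda\cap T_j$ has dimension $k_j$, with $k=\sum k_j>0$, has smaller dimension.

The Lagrangian $\Lambda'=\Lambda/\bigoplus I_j$ of $\bigoplus I_j^\perp/I_j$ has dimension $d'=d-k$. It meets each summand trivially, and its form has rank at most $l$. Put $c=\max(0,l-d')$. Such $\Lambda'$ form a family of dimension at most $e(d')+\binom c2$. For $c=0$ this follows from transversality, and for $c>0$ the bound equals $\binom{d'}2$.

The isotropic space $I_j$ depends on $k_jl_j-k_j(3k_j+1)/2$ parameters. So the stratum has dimension at most
$$e(d)+\binom c2-\sum_jk_j\Big(l-l_j+\frac{3k_j-1}2\Big).$$
If $c=0$, this is less than $e(d)$. Suppose $c>0$. Since $\Lambda'$ meets each summand trivially, $l_j-2k_j\le d'=l-c$. Hence for $k_j\ge1$ the bracket is at least $l-l_j+k_j\ge c/2$. Since $k>c$, the sum exceeds $c^2/2>\binom c2$. ∎

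### 3.3. A resolution and its cohomology

Assume $d>l$. For $A=\{a_1>\dots>a_k\}\subset\{0,\dots,d-l\}$, put $h(A)=\sum a_i$. Let $\nu(A)$ be the partition with Frobenius coordinates
$$(a_1,\dots,a_k\mid a_1+l-1,\dots,a_k+l-1),$$
where arms and legs exclude the diagonal box.

Consider the polynomial functions on $\operatorname{Hom}(\Lambda,\mathbb C^l)$ that transform under $O_l$ by $\det^\epsilon$. They form a module over $\mathrm{Sym}(\mathrm{Sym}^2\Lambda)$, supported on the forms of rank at most $l$. On the rank $l$ locus, this module is the line bundle $\det(\Lambda/\Lambda_0)^\epsilon$. The $h$-th term of its equivariant minimal free resolution is generated by
$$\mathcal R_h=\bigoplus_{h(A)=h,\ \ \#A\equiv\epsilon\ (2)}S_{\nu(A)}\Lambda.$$
This is [JPW] for $\epsilon=0$, and a case of [SSW, §4] in general. The $\nu(A)$ are the partitions that the modification rule for $O_l$ sends to $\emptyset$ or $(1^l)$. The resolution has length $\binom{d-l+1}2$, and it begins with
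$$(\mathcal R_0,\mathcal R_1)=\begin{cases}(\mathcal O,\ S_{(2^{l+1})}\Lambda),&\epsilon=0,\\ (\bigwedge^l\Lambda,\ S_{(2,1^l)}\Lambda),&\epsilon=1.\end{cases}$$

Pull this complex back to $OG$ along $q$. By Lemma 4 and generic perfection [BV, Theorem 3.5], we get a resolution $\mathcal R_\bullet\to\mathcal Q$ of a Cohen–Macaulay sheaf on $X$. In particular, a section of $\mathcal Q(m)$ that vanishes at every point of $X^\circ$ is zero.

**Lemma 5.** *Suppose $H^i(OG,S_{\nu(A)}\Lambda(m))\ne0$, and put $h=h(A)$.*

*(a) We have $h-i\ge\#\{a\in A:a>0\}$.*

*(b) If $m\ge4$ and $h\ge2$, then $h-i\ge2$.*

*(c) If $m=3$, the nonempty sets $A$ with nonzero cohomology are exactly the progressions $\{a,a+(l+1),\dots,a+(k-1)(l+1)\}$ with $a\in\{0,1\}$. For these, $h-i=k-1+a$. On each component of $OG$, the cohomology is irreducible with highest weight $((3/2)^{d-j},(1/2)^j)$, up to the last sign, where $j=k(l+1)-1+a$.*

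*Proof.* Apply Bott's theorem in type $D_d$. The highest weight plus the half-sum of positive roots has entries $m/2+r-1-\nu_r$ for $1\le r\le d$. These are the numbers
$$\tfrac m2-a-1\quad(a\in A),\qquad\tfrac m2+c\quad(0\le c<d,\ \ c-l+1\notin A).\tag{4}$$
Cohomology is nonzero exactly when no two entries sum to zero. In that case $i$ is the number of pairs with negative sum. Put $n=m+l-2$. The nonvanishing condition reads:

* (i) $a+a'\ne m-2$ for distinct $a,a'\in A$;
* (ii) if $a\in A$ and $a\ge m-1$, then $a-n\in A$.

Moreover $i=\sum_{a\in A}i(a)$, where
$$i(a)=\#\{a'\in A:a'<a,\ a+a'\ge m-1\}+\#\{c:0\le c\le a-m,\ c-l+1\notin A\}.$$

We have $i(0)=0$. For $1\le a\le m-2$, only elements $a'$ with $1\le a'<a$ contribute, so $i(a)\le a-1$. For $a\ge m-1$, the formula becomes
$$i(a)=a-m+1+\#\{a'\in A:a-n\le a'<a\}.\tag{5}$$
The elements counted here are distinct modulo $n$. By (ii), each is congruent to an element of $A\cap[0,m-2]$. By (i), that set does not contain both $0$ and $m-2$, so it has at most $m-2$ elements. Thus again $i(a)\le a-1$, which proves (a).

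For (b), by (a) we may assume that $h$ is the only positive element of $A$. If $h\le m-2$, then $i=0$. Otherwise (ii) gives $A=\{n,0\}$, and (5) gives $h-i=m-2\ge2$.

For (c), conditions (i) and (ii) give the list, and (5) gives $h-i$. The absolute values of the entries (4) are $\frac12,\frac32,\dots,d+\frac12$ with $j+\frac12$ omitted. This gives the highest weight. ∎

### 3.4. Proof of Proposition 3

Let $M^{[j]}$ be the space of $\mathfrak g$-highest weight vectors of weight $(j,0,\dots,0)$ in $M$. We use skew Howe duality for $(O(V),\mathfrak{so}(T))$ [Ho, §3.8]. It gives $M^{[j]}=0$ for $j>d$. For $0\le j\le d$, the space $M^{[j]}$ is the sum of two irreducible $\mathfrak{so}(T)$-modules. Their highest weights are $((m/2)^{d-j},(m/2-1)^j)$ and the same weight with the last sign changed. These two summands are the eigenspaces of $\rho$.

The vectors $\prod_{a=1}^j(e_1\otimes y_a)u_\Lambda$ span a subbundle $\bigwedge^j\Lambda^*(-m)$ of $M^{[j]}\otimes\mathcal O$. By Borel–Weil, its fibres over the two components of $OG$ span the two summands respectively. For $j=\epsilon l$, write $M_G$ for the summand belonging to a component $G$.

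The subspace $Y_\epsilon$ lies in $M^{[\epsilon l]}$. It is $\rho$-stable, since $\rho$ acts on $H_\epsilon$ fixing $v_\epsilon$. So $Y_\epsilon=\bigoplus_G(Y_\epsilon\cap M_G)$.

**Case $d\le l$.** Here $X^\circ$ is dense in $OG$, so the $u_\Lambda^\epsilon$ span all of $M^{[\epsilon l]}$.

**Case $d>l$ and $m\ge4$.** Let $\zeta=(e_1\wedge e_2)t\in\mathfrak g[t]$. Put $k=l+1$ if $\epsilon=0$, and $k=1$ if $\epsilon=1$. Integrability gives $\zeta^kv_\epsilon=0$, so $\zeta^kY_\epsilon=0$.

Let $V'=\langle e_1,e_2\rangle$. Since $V'$ is isotropic, Clifford multiplication on $u_\Lambda$ embeds $\bigwedge(V'\otimes\Lambda^*)(-m)$ in $M\otimes\mathcal O$. On this subbundle, $\zeta$ acts, up to a nonzero constant, as multiplication by
$$(e_1\wedge e_2)\otimes q_\Lambda\in\textstyle\bigwedge^2V'\otimes\mathrm{Sym}^2\Lambda^*.$$
By the skew Cauchy formula, the $GL(V')$-highest weight vectors of weights $(\epsilon l,0)$ and $(\epsilon l+k,k)$ form the subbundles $\mathcal R_0^*(-m)$ and $\mathcal R_1^*(-m)$.

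The map $\zeta^k$ between these subbundles is the transpose of the differential $\mathcal R_1\to\mathcal R_0$, up to a nonzero constant. Indeed, both come from nonzero $GL(\Lambda)$-maps $\mathcal R_1\to\mathcal R_0\otimes\mathrm{Sym}^k(\mathrm{Sym}^2\Lambda)$, and the space of such maps is one-dimensional.

Let $f\in M^*$ vanish on all the $u^\epsilon_\Lambda$, and fix a component $G$. Restricting $f$ to $\mathcal R_0^*(-m)$ gives $f_0\in H^0(G,\mathcal R_0(m))$. Its image in $\mathcal Q(m)$ vanishes on $X^\circ\cap G$, so it is zero. Lemma 5(b) gives $H^{h-1}(\mathcal R_h(m))=0$ for all $h\ge2$. Hence $f_0$ lifts to some $f_1\in H^0(G,\mathcal R_1(m))$.

The restriction map $M^*\to H^0(G,\mathcal R_1(m))$ is nonzero and $\mathfrak{so}(T)$-linear, so it is onto by Borel–Weil. Thus there is $f'\in M^*$ such that $f-f'\circ\zeta^k$ vanishes on $M_G$. It follows that $f$ vanishes on $Y_\epsilon\cap M_G$. This holds for both components, so $f$ vanishes on $Y_\epsilon$.

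**Case $d>l$ and $m=3$.** By Lemma 5(a), $\mathcal Q(3)$ has no higher cohomology, and $H^0(\mathcal R_0(3))\to H^0(\mathcal Q(3))$ is onto. The map $M^*\to H^0(\mathcal R_0(3))$ is also onto. So the span of the $u^\epsilon_\Lambda$ has dimension $\chi(\mathcal Q(3))$. By Lemma 5(c),
$$\chi(\mathcal Q(3))=\sum_{j\equiv\epsilon l}\dim M^{[j]}-\sum_{j\equiv-\epsilon l-1}\dim M^{[j]},$$
where $j\ge0$ and the congruences are modulo $2l+2$. This is the Kac–Walton formula for the coefficient of $[\epsilon\psi]$ in the class of $M$ in the level $2l$ fusion ring of $\mathfrak{sl}_2$. By (F2), it equals $\dim Y_\epsilon$. ∎

## 4. Theorem C for one curve

Let $C_0$ be obtained from $\mathbb P^1$ by identifying $g$ pairs of finite points $z_i,z_i'$, with $p=\infty$. Let $C_\tau$ be the smoothing given near each node by $xy=\tau^2$, where $x=t-z_i$ and $y=t-z_i'$.

Let $\eta_i$ be the orthogonal line bundle on this family obtained by gluing with the sign $-1$ across the $i$-th neck. For $\tau\neq0$, the $\eta_i$ are independent in $J_2(C_\tau)$. Take $\alpha=0$ or $\alpha=\eta_1$. Then $E_\alpha$ is $V\otimes\mathcal O$ glued by elements $\rho_i\in\{1,\rho\}$.

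### 4.1. Blocks on the nodal curve

Apply (F2) to the $2g$ points. The space $B=B_\epsilon(C_0,\alpha)$ consists of the functionals on $\bar H$ invariant under the $\rho_i$-twisted diagonal copies of $\mathfrak g$. So $B=\bigoplus B_{\vec\lambda}$, where $B_{\vec\lambda}$ is supported on the isotypic component of
$$R_{\vec\lambda}=\boxtimes_{i=1}^g\big(V_{\lambda_i}\boxtimes{}^{\rho_i}V_{\lambda_i}^*\big).$$
The dimension of $B_{\vec\lambda}$ is the multiplicity of $R_{\vec\lambda}$ in $\bar H$. It is unchanged when any $\lambda_i$ is fused with $\psi$, since $\psi$ is self-dual and $\rho$-invariant, and $[\psi]^2=1$.

Call $\lambda$ *small* if $2\lambda^1\le l$. Its *type* is the least $k\in\{l-2,l-1,l\}$ such that $k-2\lambda^1\in2\mathbb Z_{\ge0}$. The type is $l$ exactly when $2\lambda^1=l$. So fusion with $\psi$ is a bijection from the small weights of type less than $l$ to the level $l$ weights that are not small.

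For $\mathbf k\in\{l-2,l-1,l\}^g$, let $B^{\mathbf k}$ be the sum of the $B_{\vec\lambda}$ in which each $\lambda_i$ is small of type $k_i$. Put $n(\mathbf k)=\#\{i:k_i<l\}$. We obtain
$$\dim B=\sum_{\mathbf k}2^{n(\mathbf k)}\dim B^{\mathbf k}.\tag{6}$$

### 4.2. Sheaves on the nodal curve

Fix $\mathbf k$. Apply §3 with $T_i=\mathbb C^{k_i}$ at $z_i$, and the same space with the opposite form at $z_i'$. Here $d=\sum k_i$, so the hypotheses hold. For $\Lambda\in X^\circ$, let $\mathcal F_\Lambda$ be the sheaf on $C_0$ of sections of $\mathcal G$ whose evaluations at $z_i$ and $z_i'$ agree for all $i$. It has an $\omega$-valued form and $\chi(\mathcal F_\Lambda)=0$.

**Lemma 6.** *The functionals $\phi_{\mathcal F_\Lambda}|_{H_\epsilon}$ span the sum of those $B_{\vec\lambda}$ for which $k_i-2\lambda_i^1\in2\mathbb Z_{\ge0}$ for all $i$.*

*Proof.* Let $\mathsf D\subset V\otimes T$ be the graph of $\bigoplus\rho_i\otimes1$. It is Lagrangian, and $L_{\mathcal F_\Lambda}=\mathrm{ev}^{-1}\mathsf D$. Let $\mathrm{tr}:M\to M/\mathsf DM\cong\mathbb C$ be the projection. Then $\mathrm{tr}\circ\Phi_\Lambda$ is nonzero and kills $L_{\mathcal F_\Lambda}W$, so it equals $\phi_{\mathcal F_\Lambda}$. By Proposition 3, the span in question is
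$$\{\mathrm{tr}\circ\Phi:\Phi\in\operatorname{Hom}_{\mathfrak g^{\oplus2g}}(\bar H,M)\}.$$

Realize $M$ as $\bigotimes_iCl(V\otimes T_i)$. The two branches at the $i$-th node act by left multiplication and by signed, $\rho_i$-twisted right multiplication. Then $\mathrm{tr}$ is the product of the traces of the regular representations.

As a left $\mathfrak g$-module, $Cl(V\otimes T_i)$ is a multiple of $\Delta^{\otimes k_i}$, where $\Delta$ is the full spin representation. Tensoring with $\Delta$ adds to a highest weight each $(\pm\frac12,\dots,\pm\frac12)$ that keeps it dominant. So the constituents are exactly the $V_\lambda$ with $k_i-2\lambda^1\in2\mathbb Z_{\ge0}$. This gives one inclusion.

For each such $\lambda$, the image of $U(\mathfrak g)$ in $Cl(V\otimes T_i)$ has a factor $\operatorname{End}V_\lambda$, whose unit has nonzero trace. So each allowed $R_{\vec\lambda}$ has an embedding $\iota$ in $M$ such that $\mathrm{tr}\circ\iota$ spans its line of invariant functionals. Every element of $B_{\vec\lambda}$ is therefore $\mathrm{tr}\circ\iota$ composed with a module map $\bar H\to R_{\vec\lambda}$. This gives the other inclusion. ∎

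The sum in Lemma 6 consists of $B^{\mathbf k}$ and certain $B^{\mathbf k'}$ with $\sum k_i'<\sum k_i$. For each $\mathbf k$, choose $\dim B^{\mathbf k}$ sheaves $\mathcal F_\Lambda$ whose functionals project to a basis of $B^{\mathbf k}$. Call the resulting collection, over all $\mathbf k$, $\mathcal S$. By triangularity, the functionals of the members of $\mathcal S$ are linearly independent on $H_\epsilon$.

### 4.3. Smoothing

By (3), near the $i$-th node $\mathcal F_\Lambda$ is an orthogonal sum of

* $k_i$ copies of $(\mathcal O,\,dx/x)$, and
* $l-k_i$ copies of $(\mathbb C\{x\}\oplus\mathbb C\{y\},\,(dx,-dy))$.

A summand of the first kind extends to the family as $(\mathcal O,dx/x)$.

For the second kind, write $x=\tilde x^2$, $y=\tilde y^2$ and $\tau=\tilde x\tilde y$. Take the module of odd functions of $(\tilde x,\tilde y)$, with the form $(f,f')\mapsto ff'\,dx/x$. It is flat over $\tau$, restricts to the given summand at $\tau=0$, and is an $\omega$-orthogonal line bundle for $\tau\ne0$. Its generators $\tilde x$ and $\tilde y$ at the two ends of the neck have squares $dx$ and $-dy$.

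Glue these local families to the constant family $\mathcal G$ away from the necks. This gives a flat family $\mathcal F_\tau$ with $\mathcal F_0=\mathcal F_\Lambda$, which is $\omega$-orthogonal for $\tau\ne0$.

If $k_i<l$, we may glue one summand of the second kind using $-\tilde y$ in place of $\tilde y$. This leaves $\mathcal F_0$ unchanged and multiplies $\det\mathcal F_\tau$ by $\eta_i$. So a member of $\mathcal S$ of type $\mathbf k$ has $2^{n(\mathbf k)}$ smoothings with pairwise distinct determinants. By (6), we have constructed $\dim B$ families in all.

Group these families by determinant. Within a group, the limits are distinct members of $\mathcal S$. By Lemma 1, their functionals remain independent on $H_\epsilon$ for small $\tau$. For $\tau\neq0$, different groups lie in independent subspaces by Lemma 2.

We thus have $\dim B$ independent functionals in $B_\epsilon(C_\tau,\alpha)$. By (F1) they form a basis. This proves Theorem C for $(C_\tau,\alpha)$ when $\tau\ne0$ is small.

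## 5. Theorem C for all curves

The argument extends Belkale's flatness results [Bel2, Bel3]. Let $\phi_\beta$ be the functional of $\mathcal F_\beta=\kappa^{\oplus(l-1)}\oplus\kappa\beta$. By uniformization in rank $l$, the functionals $\phi_{\mathcal F}$ are exactly the $\phi_\beta\circ\delta$, with $\beta\in J_2$ and $\delta\in O_l(K)$.

Let $\mathcal H\subset\operatorname{Hom}_{\hat{\mathfrak g}}(H_\epsilon,W)$ be the span of the maps $\delta|_{H_\epsilon}$. It does not depend on the curve, and it embeds in $W$ by evaluation at $v_\epsilon$. It is stable under $\widehat{\mathfrak{so}}_l$, because the real root vectors act locally nilpotently and exponentiate to elements of $O_l(K)$. Hence it is stable under the operators $\mathrm{Vir}''(D)$. We must show that the $\phi_\beta\circ\iota$, for $\iota\in\mathcal H$, span $B_\epsilon(C,\alpha)$.

Consider a family of smooth triples $(C,p,\alpha)$ over a smooth affine base. Working étale locally, choose $s$, $\kappa$, all the $\beta$, and the trivializations at $p$. Lift a vector field $\partial$ on the base to the affine complement of the section $p$. Near $p$ the lift has the form $\partial+D\partial_s$.

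The lift acts canonically on $E_\alpha$, on $\kappa$ and on each $\beta$. So $\partial+\mathrm{Vir}(D)$ preserves $L_{\mathcal F_\beta}W$. By Lemma 1,
$$\phi_\beta\circ(\partial+\mathrm{Vir}(D))=(\partial+c_\beta)\circ\phi_\beta$$
for some function $c_\beta$ on the base. Likewise $\partial+\mathrm{Vir}'(D)$ preserves $\mathfrak g_{\rm out}H_\epsilon$. It gives the WZW connection on the bundle of blocks:
$$\nabla_\partial\phi=\partial\circ\phi-\phi\circ(\partial+\mathrm{Vir}'(D)).$$
Using (2) and the $\hat{\mathfrak g}$-linearity of $\iota$, we get
$$\nabla_\partial(\phi_\beta\circ\iota)=\phi_\beta\circ\mathrm{Vir}''(D)\,\iota-c_\beta\,\phi_\beta\circ\iota.$$

So the subsheaf generated by the $\phi_\beta\circ\iota$ is stable under $\nabla$. The quotient is a coherent sheaf with a connection, hence locally free. The codimension of the span is therefore locally constant.

The moduli space of triples $(C,p,\alpha)$ has two connected components, given by $\alpha=0$ and $\alpha\neq0$. By §4, the codimension is zero at a point of each. This proves Theorem C. ∎

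## 6. Proofs of Theorems A and B

Theorem C and Lemma 2 give
$$B_\epsilon(C,\alpha)=\bigoplus_{\beta\in J_2}H^0(\mathcal M^\epsilon(m,\alpha),\mathcal P_{l,\beta}),\tag{7}$$
and show that the $\beta$-summand is spanned by the $\theta_{F\otimes\kappa}$ with $F\in\mathcal M(l,\beta)$. Fix $\beta$, and let $S^{\epsilon\epsilon'}$ be the span of those sections with $F\in\mathcal M^{\epsilon'}(l,\beta)$.

**Lemma 7.** *We have $H^0(\mathcal M^\epsilon(m,\alpha),\mathcal P_{l,\beta})=S^{\epsilon0}\oplus S^{\epsilon1}$. Reversal of orientation acts on $S^{\epsilon\epsilon'}$ by $(-1)^{\epsilon'}$.*

*Proof.* The reflection $\rho$ is an automorphism of $E_\alpha$ of determinant $-1$. So it induces reversal of orientation on $\Gamma\backslash Gr^\epsilon$, and it preserves $L_{\mathcal F_\beta}$. By (F3), the natural action on sections of $\mathcal P_{l,\beta}$ is the action of $\rho$ on functionals, scaled so as to fix $\phi_\beta$.

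Let $F\in\mathcal M^{\epsilon'}(l,\beta)$ be given by $\delta\in SO_l(K)$, so that $\phi_{F\otimes\kappa}=\phi_\beta\circ\delta$. The elements $\rho$ and $\delta$ commute on $\mathbb H$, so they commute on $W$ up to a scalar. To compute it, normalize $\rho v_0=v_0$.

If $\epsilon'=0$, then $\delta v_0$ lies in the $\widehat{\mathfrak{so}}_l$-module generated by $v_0$. If $\epsilon'=1$, it lies in the module generated by $\prod_{i=1}^m(w_i\otimes fs^{-1})v_0$, where $(w_i)$ is a basis of $V$ and $f\in\mathbb C^l$ is a nonzero isotropic vector. On these modules $\rho$ acts by $1$ and by $\det\rho=-1$ respectively. Thus $\rho\delta=(-1)^{\epsilon'}\delta\rho$, and the lemma follows. ∎

**Proof of Theorem A.** The statement about line bundles is Lemma 2(a). Exchanging the roles of $m$ and $l$, let
$$\tilde S^{\epsilon\epsilon'}\subset H^0(\mathcal M^{\epsilon'}(l,\beta),\mathcal P_{m,\alpha})$$
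be the span of the $\theta_{E\otimes\kappa}$ with $E\in\mathcal M^\epsilon(m,\alpha)$.

On the component $(\epsilon,\epsilon')$ of the product, the Pfaffian section is a tensor in the product of two finite-dimensional spaces of sections. The stacks are reduced, so evaluations at points span the duals of these spaces. The left and right contractions of the tensor therefore have images $S^{\epsilon\epsilon'}$ and $\tilde S^{\epsilon\epsilon'}$. Hence it induces an isomorphism
$$(S^{\epsilon\epsilon'})^*\cong\tilde S^{\epsilon\epsilon'}.\tag{8}$$
By Lemma 7, applied on both sides, the map in Theorem A is the direct sum of these four isomorphisms. ∎

**Proof of Theorem B.** We have $\mathcal N^\epsilon(m)=\mathrm{Spin}_m(C-p)\backslash Gr^\epsilon$, and this group has no nontrivial characters [LS, BLS]. So every $\mathcal P_{l,\beta}$ pulls back to $\mathcal P^l$, and $H^0(\mathcal N^\epsilon(m),\mathcal P^l)\subset B_\epsilon(C,0)$. By (7),
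$$H^0(\mathcal N^\epsilon(m),\mathcal P^l)=\bigoplus_\beta H^0(\mathcal M^\epsilon(m,0),\mathcal P_{l,\beta}).\tag{9}$$
This proves (1).

By (8), the dual of the $\beta$-summand is $\tilde S^{\epsilon0}\oplus\tilde S^{\epsilon1}$. By Lemma 7 with $m$ and $l$ exchanged, this is the $(-1)^\epsilon$-eigenspace in $H^0(\mathcal M(l,\beta),\mathcal P_\kappa^m)$. This proves (2).

If $l$ is odd, $F\mapsto F\otimes\beta$ identifies $(\mathcal M(l,\beta),\mathcal P_\kappa^m)$ with $(\mathcal M(l,0),\mathcal P_{\kappa\beta}^m)$. If $m$ is odd, then $\mathcal P_{\kappa\beta}^m\cong\mathcal P_{m,\beta}$, because $\mathcal P_{\kappa\beta}^2\cong\mathcal P_\kappa^2$. Sum the isomorphisms of part (2) over $\epsilon$, and apply (9) with $m$ and $l$ exchanged. This proves (3). ∎

## 7. A check in genus one

This section is not used above. Let $g=1$, $m=2a+1$ and $l=2b+1$. Write $N_x$ for the degree zero line bundle corresponding to $x\in C$, and take $E=\mathcal O\oplus\bigoplus_{i=1}^a(N_{x_i}\oplus N_{x_i}^{-1})$.

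Take $\mathcal F$ to be either one nontrivial theta characteristic plus $b$ pairs $N_{y_j}\oplus N_{y_j}^{-1}$, or the sum of all three plus $b-1$ such pairs. These four choices have four different determinants.

Up to nonzero factors depending on $x$ alone or on $y$ alone, the Pfaffian is $\prod_{i,j}(\wp(x_i)-\wp(y_j))$. By the dual Cauchy identity, its rank is $\binom{a+b}a$ in the first three cases and $\binom{a+b-1}a$ in the last. The total
$$3\binom{a+b}a+\binom{a+b-1}a$$
is the number of level $l$ weights of $\mathfrak{so}_m$, which is $\dim H^0(\mathcal N^0(m),\mathcal P^l)$. This agrees with Theorem B(1).
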